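# The Planar Lorentz Mirror Model at Stretched Exponential Times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a light ray among randomly placed mirrors of small density $p$ on $\mathbb Z^2$. We prove that it converges to Brownian motion on every time scale $T$ with $p^{-1}\ll T\le\exp(p^{-1/60})$. In particular, with probability tending to one, it travels a distance $\exp(p^{-1/60}/2)$ before closing up. To the best of our knowledge, diffusion on all polynomial time scales was previously known only in dimensions four and higher. The proof carries the method of characteristics from Dyson Brownian motion over to this deterministic dynamics.

## 1 Introduction

Lorentz proposed a particle moving among fixed random scatterers as a model of electrical conduction. All the randomness lies in the environment, and the basic question is whether the deterministic motion nevertheless diffuses.

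The mirror model of Ruijgrok and Cohen [RC] is the standard lattice version. Each site of $\mathbb Z^2$ independently carries a two-sided diagonal mirror with probability $p$, the two orientations being equally likely. A ray $X_t$ leaves the origin in a uniformly chosen lattice direction, moves at unit speed, and is reflected by the mirrors. For small $p$ there are three regimes.

1. For $T$ of order $p^{-1}$, the ray meets a bounded number of mirrors and is close to a Markovian random flight.
2. For $p^{-1}\ll T\ll p^{-2}$, up to logarithms, it crosses its own path but is unlikely to meet a mirror twice. It can still be coupled to the flight.
3. For $T\gg p^{-2}$, it returns to old mirrors many times and the coupling fails. Brownian behavior is nevertheless predicted as long as $p\log T\ll1$ [OP, NSSO].

This paper proves diffusion deep inside the third regime. Our main result, Theorem 5.1, states that as $p\to0$,

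$$\big(\sqrt{p/T}\,X_{Tt}\big)_{t\ge0}\Longrightarrow\text{standard planar Brownian motion},\qquad\text{if }\ pT\to\infty\ \text{ and }\ T\le\exp(p^{-1/60}).$$

The exponent $1/60$ is not optimal, the predicted one being $1$. We do not decide whether all trajectories are finite for fixed $p$.

The method comes from the work of Adhikari and Huang [AH] on the edge of Dyson Brownian motion, which builds on Huang and Landon [HL]. They follow a resolvent along a characteristic, whose displacement represents the mean effect of the noise that has not yet been added. The leading drift then cancels. The remaining errors are integrated against $\operatorname{Im}m_t/\operatorname{Im}z_t$, which costs only a logarithm, and a stopping time closes the argument. Near the edge, they measure the errors by the position relative to the moving edge, since the distance to the real axis is too weak.

We construct such a characteristic for the ray. We group most mirrors into *switches*, which are conditionally independent uniform permutations, and reveal the switches in random order. Each unrevealed switch is replaced by its mean. This interpolates between a Markov chain and the true dynamics.

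The difficulty is that diffusion takes place at the edge of the spectrum of the transition operator, where the resolvent is as large as the number of collisions. We therefore measure every error by the Dirichlet energy of the current chain. When a set $U$ of switches remains, a Ward identity bounds the average energy of one switch by a fraction $1/|U|$ of a fixed total, and the sum of these fractions is a logarithm. The stopping time keeps return probabilities small and controls the few configurations in which the same mirror is used twice in succession.

### 1.1 Earlier Results in the Literature

For $p=1$, all trajectories are finite by comparison with critical bond percolation; see [BT, G]. The same is conjectured for every $p>0$. Kozma and Sidoravicius [KS] proved that, for every $p$, the ray reaches distance $n$ with probability at least $1/(2n+1)$.

The closest result to ours is due to Elboim, Gloria and Hernández [EGH]. They proved diffusive behavior on all polynomial time scales in dimensions $d\ge4$, by a multiscale argument related to that of Elboim and Sly [ES] for the interchange process. These arguments use the scarcity of self-intersections in high dimension. Lutsko and Tóth [LT] developed couplings beyond the kinetic scale for the continuum Lorentz gas. For quantum counterparts of the planar problem, see Black, Drogin and Hernández [BDH] and Lai and Yang [LY].

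Characteristics were also used for random matrices by von Soosten and Warzel [SW]. The idea of eliminating the vertices of a network in random order, and treating the error as a martingale measured in energy, is taken from Kyng and Sachdeva [KyS] and its directed extension [C+]. Our switches are similar in spirit to the switchings used for random regular graphs [BKY]. Section 3 uses the forward–backward martingale argument of [LZ, SVY].

## 2 Background

In this section we define the switches and two Markov chains, and state what we need about the environment. Throughout, $p$ is sufficiently small, and the constants $c,C$ do not depend on $p$ or $T$. Set

$$\Lambda=p^{-1/60},\qquad k=\lceil p^{-4/5}\rceil,\qquad \delta=pk\sim\Lambda^{-12},\qquad m=pk^2/2\asymp\delta^{-3},$$

$$\kappa=\Lambda^{-6},\qquad J=\lceil10\Lambda/\delta\rceil,\qquad \rho=2\Lambda J,\qquad L=\lceil e^{2\Lambda}\rceil .$$

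We work on the torus $(\mathbb Z/kL\mathbb Z)^2$, which has at most $e^{5\Lambda}$ sites. This does not change the law of the displacement up to times $O(e^\Lambda)$.

Divide the torus into $k\times k$ *cells*, indexed by $B\in(\mathbb Z/L\mathbb Z)^2$. The $k$ rows and $k$ columns of a cell are its *lines*. A mirror is *isolated* if its two lines contain no other mirror. The isolated mirrors of one orientation in one cell form a *switch* $s$. If there are $m_s$ of them, they occupy $m_s$ rows and $m_s$ columns, and their positions define a bijection $\sigma_s$ between these rows and columns. We regard $\sigma_s$ as an involution on the lines of $s$.

Let $\mathcal F_0$ be generated by the non-isolated mirrors and by the set of lines of each switch.

**Lemma 2.1.** *Given $\mathcal F_0$, the bijections $\sigma_s$ are independent and uniform.*

*Proof.* Every choice of the bijections gives a configuration with the same $\mathcal F_0$-data and the same number of mirrors. ∎

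A *port* is a line of a switch together with a velocity parallel to it. Let $\Omega$ be the set of ports. A port serves as an *entrance* when the ray enters the cell along it, and as an *exit* when the ray leaves along it. The switch $s$ sends its $4m_s$ entrances to its exits by a permutation $\Sigma_s$. We identify permutations with their transition matrices, and write $\bar\Sigma_s=\mathbb E[\Sigma_s\mid\mathcal F_0]$.

The trajectory from an exit $b$ to the next entrance $Wb$ is a *wire*. It is *straight* if it meets no mirror. The wires and the bijection $W$ are $\mathcal F_0$-measurable. The time reversal of a wire is a wire. No wire is its own reversal, because the ray makes no U-turns.

The *averaged chain* is the Markov chain on entrances obtained by replacing every $\Sigma_s$ by $\bar\Sigma_s$.

A *node* is a triple $u=(B,v,v')$, where $v\perp v'$ are unit velocities. It specifies the switch $s$ in $B$ that turns $v$ into $v'$, and consists of its entrances with velocity $v$ and its exits with velocity $v'$. Put $m_u=m_s$, and let $K_{uw}$ be the number of wires from $u$ to $w$. On nodes, the averaged chain has transition matrix $P_{uw}=K_{uw}/m_u$ and invariant measure $(m_u)$.

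The *reference chain* $\hat P$ moves from $(B,v,v')$ to $(B+jv',v',v'')$ with probability $\pi(j)/2$ for each $v''\perp v'$, where

$$\pi(j)=\frac{\delta(1-\delta)^{j-1}}{1-(1-\delta)^J},\qquad1\le j\le J.$$

It is doubly stochastic. With $u^*=(B,-v',-v)$, time reversal gives

$$K_{uw}=K_{w^*u^*},\qquad\hat P_{uw}=\hat P_{w^*u^*},\qquad m_u=m_{u^*}.\tag{2.1}$$

The following proposition is proved in Appendix A.

**Proposition 2.2.** *For a suitable $C$, the $\mathcal F_0$-measurable event $\mathcal G$ on which the following statements hold has probability at least $1-e^{-\Lambda}$.*

1. *Every wire stays within $\rho$ cells of its starting point.*
2. *At most $C\Lambda\delta m$ of the wires leaving any switch are not straight.*
3. *For every node $u$, we have $\sum_w|K_{uw}-m\hat P_{uw}|\le C\Lambda\delta m$. In particular, $m/2\le m_u\le2m$.*

We will use two concentration bounds. The first is Freedman's inequality [F]: a martingale started at $0$, with increments bounded by $b$ and predictable quadratic variation at most $V$, exceeds $x$ with probability at most $\exp(-x^2/(2V+2bx))$. The second is elementary.

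**Lemma 2.3.** *Let $Z=\sum_{i\le M}A_{i\sigma(i)}$, where $\sigma$ is a uniform permutation and $0\le A_{ij}\le4$. Then $\mathbb Ee^{\theta Z}\le e^{6\theta\mathbb EZ}$ for $0\le\theta\le1/4$.*

*Proof.* Use $e^{\theta A_{ij}}\le1+2\theta A_{ij}$ and expand the product. Since $M!/(M-r)!\ge(M/e)^r$,

$$\mathbb Ee^{\theta Z}\le\sum_{r=0}^M\frac{(M-r)!}{M!}\frac{(2\theta M\,\mathbb EZ)^r}{r!}\le e^{2e\theta\mathbb EZ}.\qquad∎$$

## 3 The Averaged Chain

The averaged chain is the initial datum of our characteristic. In this section we fix an environment in $\mathcal G$, and show that this chain rarely returns and is diffusive. Write

$$\mathcal L=\operatorname{diag}(m_u)-K,\qquad\hat{\mathcal L}=m(1-\hat P),\qquad\mathcal E(f)=\langle f,\hat{\mathcal L}f\rangle=\frac m2\sum_{u,w}\hat P_{uw}(f_u-f_w)^2 .$$

All functions are real, and distances are measured in cells.

**Lemma 3.1.** *Let $Q\ge0$ have row and column sums at most $1$, and vanish on pairs of nodes at distance greater than $\rho$. Then $m\sum Q_{uw}(f_u-f_w)^2\le C\Lambda^4\mathcal E(f)$.*

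*Proof.* For a type $\alpha=(v,v')$, write $f_\alpha(B)=f(B,v,v')$. Let $\beta=(v',v'')$, $J_0=\lceil1/\delta\rceil$ and $d_j=\|f_\alpha-f_\beta(\cdot+jv')\|_2$. Since $\pi(j)\ge c\delta$ for $j\le2J_0$,

$$\frac m{J_0}\sum_{j\le2J_0}d_j^2\le C\mathcal E(f).$$

For $0\le h\le J_0$, both $\|f_\alpha-f_\alpha(\cdot+hv')\|_2$ and $\|f_\beta-f_\beta(\cdot+hv')\|_2$ are at most $d_j+d_{j+h}$. Averaging over $j\le J_0$ bounds their squares by $C\mathcal E(f)/m$. The same bound then holds for $\|f_\alpha-f_\beta\|_2^2$.

Each type occurs both as $\alpha$ and as $\beta$, so shifts along both axes are covered. The transitions $\alpha\to\beta$ connect all types. Hence, for all types $\alpha,\beta$ and all $h\in\mathbb Z^2$,

$$m\|f_\alpha-f_\beta(\cdot+h)\|_2^2\le C(1+\delta|h|)^2\mathcal E(f).$$

Put $V_u=\rho^{-2}\sum_{|z-u|\le2\rho}(f_u-f_z)^2$. Then $m\sum_uV_u\le C(\delta\rho)^2\mathcal E(f)\le C\Lambda^4\mathcal E(f)$. If $|u-w|\le\rho$, averaging over an intermediate node gives $(f_u-f_w)^2\le C(V_u+V_w)$. Sum this against $Q$. ∎

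**Proposition 3.2.** *For all $f,g$, we have $|\langle f,(\mathcal L-\hat{\mathcal L})g\rangle|\le C\Lambda^{-7}\sqrt{\mathcal E(f)\mathcal E(g)}$.*

*Proof.* Let $A=K-m\hat P$. Split $g_u-g_w=(g_u-g_{u^*})+(g_{u^*}-g_w)$ and symmetrize using (2.1). This gives

$$\langle f,(\mathcal L-\hat{\mathcal L})g\rangle=\frac12\sum_u(m_u-m)(f_u-f_{u^*})(g_u-g_{u^*})+\frac12\sum_{u,w}A_{uw}(f_u-f_{w^*})(g_{u^*}-g_w).\tag{3.1}$$

The row and column sums of $|A|$ are at most $C\Lambda\delta m$. Apply Cauchy–Schwarz and Lemma 3.1, and use $\Lambda^5\delta\le C\Lambda^{-7}$. ∎

A cell, switch or node is *interior* if it lies within distance $L/4$ of the origin, and *exterior* otherwise.

**Corollary 3.3.** *Start the averaged chain at an interior node $u$, and kill it when it leaves the interior. The expected number of its visits to any interior node $w$ at positive times is at most $C\Lambda^{-7}$.*

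*Proof.* Consider first the reference chain. Kesten's inequality [K] says that a sum of $n$ i.i.d. integer variables with point masses at most $\delta\le1/2$ has point masses at most $C\delta/\sqrt n$. The two coordinates of the reference chain are independent and move alternately. So on $\mathbb Z^2$ we have $\hat P^n_{uw}\le C\delta^2/n$ for $n\ge3$, while $\hat P^n_{uw}\le\delta$ for $n=1,2$.

In particular, the reference chain survives $L^2$ steps in the interior with probability at most $C\delta^2$. By the Markov property, its Green function is $\mathbf 1_{u=w}+O(\delta+\delta^2\log L)=\mathbf 1_{u=w}+O(\delta)$.

Restrict $\mathcal L$ and $\hat{\mathcal L}$ to functions vanishing on exterior nodes. Proposition 3.2 gives $\langle f,\mathcal Lf\rangle\ge\mathcal E(f)/2$, and then the resolvent identity gives

$$|\mathcal L^{-1}_{uw}-\hat{\mathcal L}^{-1}_{uw}|\le C\Lambda^{-7}\big(\mathcal L^{-1}_{uu}\hat{\mathcal L}^{-1}_{ww}\big)^{1/2}.$$

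Taking $w=u$ shows that $\mathcal L^{-1}_{uu}\le C/m$. Therefore the Green function $\mathcal L^{-1}_{uw}m_w$ equals $\mathbf 1_{u=w}+O(\Lambda^{-7})$. ∎

From now on, paths are lifted from the torus to the plane and linearly interpolated.

**Proposition 3.4.** *Start the averaged chain at a uniform port, and let $Y_i$ be its cell after $i$ steps. If $p\to0$ and $N\to\infty$, then $\delta N^{-1/2}(Y_{Nt}-Y_0)$ converges in law to standard Brownian motion, along any sequence of environments in $\mathcal G$.*

*Proof.* Let $\bar j$ be the mean of $\pi$, and put $g(B,v,v')=B+\bar jv'$. We only use differences of $g$ between nearby nodes, which are well defined on the torus. Under $\hat P$, the increment of $g$ is $(j-\bar j)v'+\bar jv''$. It has mean zero, covariance $\delta^{-2}(I+O(\delta))$ and third absolute moment $O(\delta^{-3})$.

The increments under $P$ are $O(\Lambda^2/\delta)$, and their law differs from the preceding one by $O(\Lambda\delta)$ in total variation. With $\beta=(P-1)g$, we thus have $|\beta|\le C/\delta$ and

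$$g(u_n)-g(u_0)=M_n+\sum_{i<n}\beta(u_i).$$

Here $\delta M$ is a martingale whose increments have conditional covariance $I+o(1)$ and bounded conditional third moments, uniformly. The martingale functional central limit theorem [EK, Theorem 7.1.4] shows that $\delta N^{-1/2}M_{Nt}$ converges to Brownian motion.

It remains to bound the drift, one coordinate at a time. Let $\mu$ be the invariant probability measure of $P$, let $P^*$ be its adjoint, and put $\mathcal D(f)=\mu(f(1-P)f)$. Since $\hat{\mathcal L}g=0$, formula (3.1) and Lemma 3.1 give

$$|\mu(\beta f)|\le\eta\,\mathcal D(f)^{1/2},\qquad\eta=C\Lambda^{-7}/\delta.$$

Hence $2\beta=(2-P-P^*)h$ for some $h$ with $\mathcal D(h)\le\eta^2$. Writing $h_i=h(u_i)$,

$$2\sum_{i=1}^n\beta(u_i)=\sum_{i=1}^n\big(h_{i+1}-Ph(u_i)\big)+\sum_{i=1}^n\big(h_{i-1}-P^*h(u_i)\big)+(h_1-h_0)-(h_{n+1}-h_n).$$

The first sum consists of forward martingale differences, and the second of backward martingale differences. Each summand, and each $h_{i+1}-h_i$, has second moment at most $2\mathcal D(h)$. Doob's inequality gives

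$$\mathbb E\max_{n\le tN}\Big|\sum_{i=1}^n\beta(u_i)\Big|^2\le CtN\eta^2=o(N/\delta^2).$$

Finally, $g(u_n)-Y_n=O(1/\delta)$. ∎

## 4 Estimates Along the Characteristic

In this section we compare the averaged chain with the ray. We condition throughout on $\mathcal F_0$ and assume that $\mathcal G$ holds. To record several observations of one path, we let it move on several sheets.

**Definition 4.1.** A *test with $n$ sheets* consists of the following data, chosen without reference to the $\sigma_s$.

1. A partial injection $\mathsf W$ from exits in $\Omega\times\{1,\dots,n\}$ to entrances in $\Omega\times\{1,\dots,n\}$, of the form $\mathsf W(b,j)=(Wb,j')$. It is undefined at the exits of exterior switches.
2. A set $\mathsf A$ of entrances outside the range of $\mathsf W$.
3. A set $\mathsf B$ of exits of interior switches outside the domain of $\mathsf W$.

Let $S$ be the set of interior switches. For $U\subset S$, let $\Sigma^U$ act on each sheet by $\Sigma_s$ for $s\in S\setminus U$, and by $\bar\Sigma_s$ for all other $s$. The *$U$-chain* applies $\Sigma^U$ and $\mathsf W$ alternately, and stops when $\mathsf W$ is undefined. Put

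$$F^U=\sum_{a\in\mathsf A}\mathbb P_a(\text{the $U$-chain stops in }\mathsf B)=\sum_{r\ge0}\big\langle\mathbf 1_{\mathsf A},\Sigma^U(\mathsf W\Sigma^U)^r\mathbf 1_{\mathsf B}\big\rangle .$$

This is the resolvent element that we follow. The value $F^S$ belongs to the averaged chain, and $F^\emptyset$ belongs to the true dynamics. Constants may now depend on $n$.

**Theorem 4.2.** *For every test,*

$$|\mathbb EF^\emptyset-F^S|\le C\Lambda^{-7}\sqrt{|\mathsf A||\mathsf B|}+e^{-\Lambda}|\mathsf A|.$$

### 4.1 Preliminary Estimates

Fix a test and a set $U$. For an exit $b$, let $g(b)$ be the probability that the $U$-chain started at $b$ stops in $\mathsf B$. For an entrance $a$, let $f(a)$ be the probability that the transposed chain started at $a$ stops in $\mathsf A$. On a switch $s$, write $f=\bar f_s+\tilde f_s$ and $g=\bar g_s+\tilde g_s$, where the bar denotes the average over each node on each sheet.

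**Lemma 4.3 (Ward identity).** *We have $\sum_{s\in U}\|\tilde f_s\|^2\le|\mathsf A|$ and $\sum_{s\in U}\|\tilde g_s\|^2\le|\mathsf B|$.*

*Proof.* We have $g=\mathbf 1_{\mathsf B}+\mathsf W\Sigma^Ug$, and the two terms have disjoint supports. Thus

$$\|g\|^2\le|\mathsf B|+\|\Sigma^Ug\|^2\le|\mathsf B|+\|g\|^2-\sum_{s\in U}\|\tilde g_s\|^2.$$

Transposition gives the bound for $f$. ∎

For $x,y\in U$, possibly equal, consider the following test with one sheet. Remove from $W$ the wires leaving $x$, $y$ and the exterior switches. Let $\mathsf A$ consist of the endpoints of the wires leaving $x$, and let $\mathsf B$ consist of the exits of $y$. Denote the resulting $F^U$ by $\Theta^U_{xy}$. It is the sum, over the exits of $x$, of the probability of entering $y$ without having earlier entered $x$ or the exterior.

A *$U$-wire* is the true trajectory from an exit of a switch in $U$ to the next entrance of a switch that is in $U$ or exterior. There are at most $\Theta^U_{xy}$ $U$-wires from $x$ to $y$. Two $U$-wires leave each line of $x\in U$, one from each end. The line is *tight* if both end in the same switch of $U$. It is *closed* if they join its two ends to each other.

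**Definition 4.4.** The set $U$ is *regular* if $\Theta^U_{xy}\le\kappa m$ for all $x,y\in U$, and every $x\in U$ has at most $\Lambda^{-4}m$ tight lines and at most $\Lambda^{-8}m$ closed lines.

Regularity depends only on the revealed bijections $\sigma_s$, $s\in S\setminus U$.

### 4.2 Revealing One Switch

**Proposition 4.5.** *Let $U$ be regular, let $s\in U$, and put $\Delta=F^{U\setminus\{s\}}-F^U$. With the expectation taken over $\sigma_s$ only,*

$$|\mathbb E\Delta|\le C\Lambda^{-8}\|\tilde f_s\|\|\tilde g_s\|,\qquad\mathbb E|\Delta|\le C\kappa\|\tilde f_s\|\|\tilde g_s\|.$$

*Proof.* We drop the subscript $s$, write $M=m_s$, and restrict all vectors to the ports of $s$ on the $n$ sheets.

*Step 1: the return matrix.* Let $R_{ba}$ be the probability that the $U$-chain started at the exit $b$ next enters $s$ at $a$. This matrix does not depend on $\sigma$, and its row and column sums are at most $1$.

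Write $R=R^{\rm loop}+R^{\rm far}$, where $R^{\rm loop}$ records the returns that meet no other switch of $U$. These returns are deterministic, and we call them *loops*. Since $\Theta_{ss}^U\le\kappa m$, at most $\kappa m$ loops start on each sheet, and at most $\kappa m$ end there.

Each visit to a switch $y\in U\setminus\{s\}$ is followed by a uniform exit from a node of $y$. The ensuing excursion returns to $y$ with probability at most $\kappa m/m_y\le2\kappa$, and reaches $s$ with probability at most $2\kappa$. So from $y$ the chain reaches $s$ with probability at most $2\kappa/(1-2\kappa)\le3\kappa$. Also, it uses a specified exit of $y$ with probability at most $C/m$. By time reversal, the same holds for the transposed chain. Therefore

$$\sum_aR^{\rm far}_{ba}\le3\kappa,\qquad\sum_bR^{\rm far}_{ba}\le3\kappa,\qquad R^{\rm far}_{ba}\le C/m.\tag{4.1}$$

Since there are no U-turns, a loop can begin and end on the same line only if that line is closed. Hence

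$$\sum_{a,b\text{ on the same line}}R_{ba}\le C\Lambda^{-8}m.\tag{4.2}$$

*Step 2: an exact formula.* Let $\alpha(a)$ be the sum, over starting points in $\mathsf A$, of the probability of first entering $s$ at $a$. Let $\beta(b)$ be the probability of stopping in $\mathsf B$ from $b$ without entering $s$. Then

$$\beta=(1-R\Sigma)\bar g+\tilde g,\qquad\alpha^{\mathsf T}=\bar f^{\mathsf T}(1-\Sigma R)+\tilde f^{\mathsf T}.\tag{4.3}$$

Indeed, $g=\beta+R\bar\Sigma g$ and $\bar\Sigma g=\Sigma\bar g$, and the second identity is the transposed statement. The paths that meet $s$ contribute $\alpha^{\mathsf T}\Sigma\bar g$ to $F^U$.

Once $\sigma$ is revealed, some loops may join into closed cycles. These cycles cannot be reached from $\mathsf A$. Delete one loop $b_c\to a_c$ from each cycle $c$, and call the resulting matrix $R'$. By (4.1), the series

$$H=\sum_{r\ge0}\Sigma(R'\Sigma)^r=\Sigma(1-R'\Sigma)^{-1}=(1-\Sigma R')^{-1}\Sigma$$

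converges. The paths that meet $s$ contribute $\alpha^{\mathsf T}H\beta$ to $F^{U\setminus\{s\}}$.

The row vector $\alpha^{\mathsf T}H$ vanishes at every $b_c$. So the first identity in (4.3) gives $\alpha^{\mathsf T}H\beta=\alpha^{\mathsf T}\Sigma\bar g+\alpha^{\mathsf T}H\tilde g$.

On a closed cycle, $\tilde g(b)=\bar g(b^+)-\bar g(b)$, where $b^+$ is the next exit. These differences telescope, so $H\tilde g$ vanishes at every $a_c$. The second identity in (4.3) now gives $\alpha^{\mathsf T}H\tilde g=\bar f^{\mathsf T}\Sigma\tilde g+\tilde f^{\mathsf T}H\tilde g$. Since $\bar f^{\mathsf T}\Sigma\tilde g=0$, we obtain

$$\Delta=\sum_{r\ge0}\tilde f^{\mathsf T}\Sigma(R'\Sigma)^r\tilde g.\tag{4.4}$$

*Step 3: the number of returns.* Start at a fixed entrance and apply $\Sigma$ and $R$ alternately, with $\sigma$ random. Let $\nu^*$ be the number of returns to $s$, and let $\nu\le\nu^*$ be the number when $R'$ replaces $R$. We claim that

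$$\mathbb P(\nu^*\ge1)\le C\kappa,\qquad\mathbb P(\nu^*\ge2)\le C\Lambda^{-8},\qquad\mathbb E(\nu-1)_+\le C\Lambda^{-8}.\tag{4.5}$$

Expose $\sigma$ as the chain needs it. Call a passage through $s$ *fresh* if it uses a new mirror. At each of the first $\lfloor M/2\rfloor$ fresh passages, the exit is uniform among at least $M/2$ possibilities. By Step 1, such a passage is followed by a return with conditional probability at most $C\kappa$. This proves the first bound.

If the second passage is not fresh, the first return was to the starting line or to its partner. The first event has probability at most $2n/M$, since the column sums of $R$ are at most $1$. The second has probability at most $C\Lambda^{-8}$, by (4.2). Thus $\mathbb P(\nu^*\ge2)\le C(\kappa^2+m^{-1}+\Lambda^{-8})$, which is the second bound.

Let $\xi_1\le M$ be the number of fresh passages of the $R$-chain, and let $\xi_2-1$ be its number of returns that are not loops. Then $\xi=\max(\xi_1,\xi_2)$ satisfies $\mathbb P(\xi>j)\le2(C\kappa)^{j/2}$. During a run of consecutive loops, the $R'$-chain repeats no entrance. Each mirror serves $4n$ entrances, so $\nu\le4n\xi_1\xi_2$. Consequently

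$$\mathbb E(\nu-1)_+\le64n\,\mathbb P(\nu^*\ge2)+4n\,\mathbb E[\xi^2;\xi\ge5]\le C\Lambda^{-8}.$$

This proves (4.5). The same bounds hold for the transposed chain.

*Step 4: the terms of (4.4).* The term $r=0$ is a sum of $4n$ expressions $\sum_l\phi(l)\psi(\sigma l)$, with $\phi$ and $\psi$ centered. Each has mean zero and variance $\|\phi\|^2\|\psi\|^2/(M-1)$.

By (4.5), the nonnegative matrix $\mathbb E\sum_{r\ge1}\Sigma(R'\Sigma)^r$ has row and column sums at most $C\kappa$. Schur's test and $m^{-1/2}\le\kappa$ give the bound on $\mathbb E|\Delta|$. In the same way, the terms $r\ge2$ contribute at most $C\Lambda^{-8}\|\tilde f\|\|\tilde g\|$ to $|\mathbb E\Delta|$.

It remains to treat $r=1$. Let $\mathcal C$ be the set of entrances and exits on closed cycles. Replacing $R'$ by $R$ changes this term by at most $\|\tilde f\mathbf 1_{\mathcal C}\|\|\tilde g\mathbf 1_{\mathcal C}\|$. By (4.5), each entrance or exit lies in $\mathcal C$ with probability at most $C\Lambda^{-8}$. So the expected change is at most $C\Lambda^{-8}\|\tilde f\|\|\tilde g\|$. We are left with

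$$\sum_{b,a}R_{ba}\,\mathbb E\big[\tilde f(\Sigma^{-1}b)\,\tilde g(\Sigma a)\big].$$

Let $l$ and $l'$ be the lines of $b$ and $a$. The expectation is $\mathbb E[\phi(\sigma l)\psi(\sigma l')]$, where $\phi$ and $\psi$ are restrictions of $\tilde f$ and $\tilde g$ to one node on one sheet. As they are centered, it equals

$$\begin{cases}\langle\phi,\psi\rangle/M,&l=l',\\-\langle\phi,\psi\rangle/(M(M-1)),&l\ne l'\text{ parallel},\\\phi(l')\psi(l)/(M-1),&l\perp l'.\end{cases}$$

By (4.2), the first case contributes at most $C\Lambda^{-8}\|\tilde f\|\|\tilde g\|$. The other two contribute at most $Cm^{-1}\|\tilde f\|\|\tilde g\|$, because the row and column sums of $R$ are at most $1$. ∎

### 4.3 The Stopping Time

Let $U_0=S$, and obtain $U_{t+1}$ from $U_t$ by revealing a uniformly chosen switch. Define

$$\tau=\inf\{t:U_t\text{ is not regular}\}.$$

The length of the characteristic is

$$\sum_{t<|S|}|U_t|^{-1}\le6\Lambda.\tag{4.6}$$

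**Proposition 4.6.** *We have $\mathbb P(\tau<\infty)\le e^{-\Lambda}$.*

*Proof.* Corollary 3.3 gives $\Theta^S_{xy}\le C\Lambda^{-7}m$. Two straight wires leaving the same line end in different cells. So initially every switch has at most $C\Lambda\delta m\le C\Lambda^{-11}m$ tight lines, closed lines included.

We fix $x,y\in S$, and follow each quantity until $\tau$, or until $x$ or $y$ is revealed.

*The quantity $\Theta_{xy}$.* Let $\Delta_t$ denote its increments. By Lemma 4.3, Proposition 4.5 and (4.6),

$$\sum_t|\mathbb E_t\Delta_t|\le C\Lambda^{-7}m,\qquad\sum_t\mathbb E_t|\Delta_t|\le C\kappa\Lambda m,\tag{4.7}$$

where $\mathbb E_t$ is the conditional expectation at step $t$.

We also need a bound on a single increment. Suppose that $s\notin\{x,y\}$ is revealed. In the notation of the last proof, put $\gamma(b)=\beta(b)+\sum_aR_{ba}$. Then $0\le\alpha,\gamma\le1$, and

$$\sum\alpha\le\Theta_{xs}\le\kappa m,\qquad\sum\gamma\le\Theta_{sy}+\Theta_{ss}\le2\kappa m.$$

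The paths that meet $s$ contribute at most $\alpha^{\mathsf T}\bar\Sigma\gamma\le4\kappa^2m$ before the step, and at most $\alpha^{\mathsf T}\Sigma\gamma$ after it. Lemma 2.3 with $\theta=1/4$ shows that $|\Delta_t|\le28\kappa^2m$, except with conditional probability $e^{-\kappa^2m}$. Since $\kappa^2m\asymp\Lambda^{24}$ and $|\Delta_t|\le\kappa m$ always, we may truncate all increments at $28\kappa^2m$ without affecting (4.7).

The martingale part of the truncated process has predictable quadratic variation at most $C\kappa^3\Lambda m^2$. By Freedman's inequality, it stays below $\kappa m/2$ except with probability $e^{-c\Lambda^5}$. Outside these exceptional events,

$$\Theta_{xy}\le C\Lambda^{-7}m+\kappa m/2<\kappa m.$$

*Tight and closed lines.* Suppose that $s\ne x$ is revealed.

A line of $x$ can become tight only if one of its $U_t$-wires ends at an entrance $a$ of $s$, and the other ends in some $z\in U_t\setminus\{s\}$. In addition, the $U_t$-wire leaving $\Sigma a$ must end in $s$ or $z$.

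A line can become closed only if it is already tight, with both wires ending in $s$. If $a$ is one of the two entrances, the $U_t$-wire leaving $\Sigma a$ must end in $s$ or $x$.

In both cases, $\Sigma a$ must lie in a prescribed set of at most $2\kappa m$ exits. So each count increases by at most a variable $Z$ of the form in Lemma 2.3, with $\mathbb EZ\le4\kappa c_s$. Here $c_s\le\Theta_{xs}\le\kappa m$ is the number of relevant entrances. Moreover $\sum_sc_s\le c_*$, where $c_*=8m$ for tight lines and $c_*=\Lambda^{-4}m$ for closed lines.

Take $\theta=(\kappa^2m)^{-1}$, so that $\theta\,\mathbb EZ\le4$. Lemma 2.3 gives $\mathbb Ee^{\theta Z}\le1+C\theta\kappa c_s$. Averaging over $s$ gives

$$\mathbb E_te^{\theta Z}\le\exp(C\theta\kappa c_*/|U_t|).$$

By (4.6) and Markov's inequality, the total increase is at most $C\kappa\Lambda c_*+\Lambda^2\kappa^2m$, except with probability $e^{-\Lambda^2}$. This is $O(\Lambda^{-5}m)$ for tight lines and $O(\Lambda^{-9}m)$ for closed lines.

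A union bound over at most $e^{10\Lambda}$ pairs $(x,y)$ shows that, with probability at least $1-e^{-\Lambda}$, no condition in Definition 4.4 can be the first to fail. ∎

*Proof of Theorem 4.2.* For $t<\min(\tau,|S|)$, Proposition 4.5 and Lemma 4.3 give

$$\big|\mathbb E_t[F^{U_{t+1}}-F^{U_t}]\big|\le C\Lambda^{-8}\sqrt{|\mathsf A||\mathsf B|}\,/\,|U_t|.$$

Sum over $t$ using (4.6). Since $0\le F^U\le|\mathsf A|$, removing the stopping time costs at most $e^{-\Lambda}|\mathsf A|$. ∎

## 5 Invariance Principle

We now prove the main result. Its probabilities are taken over the mirrors and the initial direction.

**Theorem 5.1.** *Let $p\to0$, and let $T=T(p)$ satisfy $pT\to\infty$ and $T\le\exp(p^{-1/60})$. Then $(\sqrt{p/T}\,X_{Tt})_{t\ge0}$ converges in law in $C([0,\infty),\mathbb R^2)$ to standard Brownian motion.*

Taking $T=\exp(p^{-1/60})$ gives the following consequence.

**Corollary 5.2.** *The probability that the ray reaches distance $\exp(p^{-1/60}/2)$ from the origin tends to $1$ as $p\to0$.*

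### 5.1 The Sequence of Collisions

Put $N=pT$. Let $\mathbb Q$ be the law of a pair (environment, entrance $a_0$) that is proportional to $\mathbb P$ times counting measure on $\Omega$. Let $a_0,a_1,\dots$ be the successive entrances of the ray, let $Y_i$ be the cell of $a_i$, and put $y_i=\delta N^{-1/2}Y_i$.

Under $\mathbb Q$, the sequence $(a_i)$ is stationary. By translation invariance, $Y_0$ is uniform, and is independent of the increments and of $\mathcal G$. Since $|\Omega|\le4kL^2\le C\delta^{-1}\mathbb E|\Omega|$, we have $\mathbb Q(\mathcal G^c)\to0$. The same statements hold with the averaged chain in place of the ray.

**Proposition 5.3.** *Under $\mathbb Q$, the process $y_{Nt}-y_0$ converges in law to standard Brownian motion.*

*Proof.* *Step 1: a test.* Fix $\theta>0$, $n\ge1$, and bounded rectangles $A_0,\dots,A_n\subset D$ with nonempty interiors. Mark each entrance independently with probability $\theta/N$. Condition on $a_0$ being marked and on $y_0\in A_0$. Let $0<\tau_1<\tau_2<\cdots$ be the times of the subsequent visits to marked entrances, and set

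$$\mathcal A=\{y_{\tau_j}\in A_j\text{ for }1\le j\le n,\ \text{ and }y_i\in D\text{ for }i\le\tau_n\}.$$

We say that a port lies in a rectangle if its rescaled cell does. For small $p$, all ports in $D$ are interior. For an exit $b$ in $D$, define

$$\mathsf W(b,j)=\begin{cases}(Wb,j)&\text{if $Wb$ is unmarked and in }D,\\(Wb,j+1)&\text{if $Wb$ is marked and in $A_j$, and }j<n.\end{cases}$$

Leave $\mathsf W$ undefined in all other cases. Let $\mathsf A$ consist of the $(a,1)$ with $a$ marked and in $A_0$. Let $\mathsf B$ consist of the $(b,n)$ with $b$ in $D$ and $Wb$ marked and in $A_n$.

Given the marks and $\mathcal F_0$, this is a test. The probability of $\mathcal A$ is $\mathbb EF^\emptyset/\mathbb E|\mathsf A|$ for the ray, and $\mathbb EF^S/\mathbb E|\mathsf A|$ for the averaged chain. Translation invariance gives $\mathbb E|\mathsf B|\le C\,\mathbb E|\mathsf A|$, with $C$ depending on the rectangles. By Theorem 4.2, the two probabilities differ by at most $C\Lambda^{-7}+e^{-\Lambda}+\mathbb Q(\mathcal G^c)=o(1)$.

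*Step 2: the value of the test.* In $O(N)$ steps the averaged chain cannot leave the interior, because $N\rho\ll L$. By Corollary 3.3, each entrance that it visits is visited again in this period with probability $O(\Lambda^{-7})$. It therefore makes $o(N)$ repeated visits in expectation, and returns to $a_0$ with probability $o(1)$. So, with error $o(1)$, the marks can be replaced by independent trials at each step.

Proposition 3.4 and Step 1 now show that, for the ray,

$$\mathbb Q(\mathcal A\mid y_0\in A_0,\ a_0\text{ marked})\longrightarrow\mathbb P\big(\zeta+\mathbf B_{T_j}\in A_j\text{ for }j\le n,\ \zeta+\mathbf B_t\in D\text{ for }t\le T_n\big).\tag{5.1}$$

Here $\zeta$ is uniform on $A_0$, $\mathbf B$ is Brownian motion, $(T_j)$ is a Poisson process of rate $\theta$, and the three are independent. Letting $D$ increase to $\mathbb R^2$, and using subrectangles of $A_0$, we deduce that

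$$(y_{\tau_j}-y_0)_{j\le n}\Longrightarrow(\mathbf B_{T_j})_{j\le n}.\tag{5.2}$$

*Step 3: the ray does not close.* Suppose that the orbit $(a_i)$ has period at most $tN$. With conditional probability at least $(1-\theta/N)^{tN}$, its only marked entrance is $a_0$, and then $y_{\tau_1}=y_0$ on the torus. By (5.2), this has vanishing probability. So the period divided by $N$ tends to infinity in probability. In (5.1) and (5.2), we may therefore take the $\tau_j$ to be the success times of Bernoulli trials that are independent of the ray.

*Step 4: conclusion.* Apply (5.1) with $n=1$, $A_0=[-u,u]^2$ and $A_1=D=[-2u,2u]^2$. Since $\mathbb P(\tau_1\ge N/\theta)\to e^{-1}$,

$$\limsup_{p\to0}\mathbb Q\Big(\max_{i\le N/\theta}|y_i-y_0|_\infty>3u\Big)\le e\,\mathbb P\Big(\sup_{t\le T_1}|\mathbf B_t|_\infty\ge u\Big)\le Ce^{-cu\sqrt\theta}.$$

For each $u>0$, the right side is $o(1/\theta)$ as $\theta\to\infty$. The increments are stationary, so this proves tightness. By (5.2), every subsequential limit has the same law as $\mathbf B$ when both are sampled at independent Poisson times of rate $\theta$. Letting $\theta\to\infty$ identifies the limit. ∎

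### 5.2 Return to Physical Time

*Proof of Theorem 5.1.* Start the ray on a uniformly chosen directed edge of the torus. Its displacement has the required law. The process is stationary, because the dynamics permutes the directed edges. Let $\mathsf N(t)$ be the number of hits of isolated mirrors up to time $t$. For integer $t$,

$$\mathbb E\,\mathsf N(t)=pt(1-p)^{2k-2}=(1+o(1))\,pt,$$

and the expected number of hits of non-isolated mirrors is at most $2\delta pt$.

*The clock.* Fix $r>0$ and let $t_0=\lfloor r/p\rfloor$. Couple the ray to a flight that turns independently with probability $p$ at each step. They agree unless a turning point of the flight is visited twice. This would force two distinct parallel segments of the flight to be collinear. For any given pair this has probability at most $p$, since the segment lengths are independent geometric variables. The number of segments up to time $t_0$ is tight.

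Hence $\mathsf N(t_0)$ converges in law to a Poisson variable of mean $r$. The means also converge, so

$$\limsup_{p\to0}\mathbb E\left|\frac{\mathsf N(t_0)}{\mathbb E\,\mathsf N(t_0)}-1\right|\le r^{-1/2}.\tag{5.3}$$

Cut $[0,Tt]$ into intervals of length $t_0$, use stationarity, and let $r\to\infty$. This shows that $\mathsf N(Tt)/N\to t$ in probability. By monotonicity, the convergence is locally uniform in $t$.

*The initial law.* Let $\Phi$ be a bounded Lipschitz function on path space. Let $\Phi_i$ be its value on the rescaled increments of the collision sequence started at the $i$-th hit, with $\Phi_i=0$ if there is no such hit. Stationarity gives

$$\mathbb E\sum_{i\le\mathsf N(t_0)}\Phi_i=\mathbb E[\mathsf N(t_0)]\;\mathbb Q[\Phi].\tag{5.4}$$

This identity holds for every bounded measurable $\Phi$. Thus, on $\{\mathsf N(t_0)\ge1\}$, the law of the sequence started at the first hit is at most $r\,\mathbb Q$, and is tight by Proposition 5.3. Shifting it by a bounded number of steps is therefore negligible. As $\mathsf N(t_0)$ is uniformly integrable, the left side of (5.4) equals $\mathbb E[\mathsf N(t_0)\Phi_1]+o(1)$.

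Using (5.3) and letting $r\to\infty$, we get $\mathbb E\Phi_1-\mathbb Q[\Phi]\to0$. So Proposition 5.3 also holds for the collision sequence of the stationary ray.

*Between collisions.* Since $k\sqrt{p/T}=\delta N^{-1/2}$, it remains to show that the motion between hits is negligible. The first hit occurs at a time of order $1/p$, which is $o(\sqrt{T/p})$.

If $N\ge\Lambda^5$, then on $\mathcal G$ every wire has rescaled diameter at most $C\rho\delta N^{-1/2}\le C\Lambda^{-1/2}$.

If $N<\Lambda^5$, the expected number of hits of non-isolated mirrors up to time $O(T)$ is $O(\delta N)=o(1)$. With high probability, all the relevant wires are then straight. Their rescaled diameters are at most $|y_{i+1}-y_i|+C\delta N^{-1/2}$, which is uniformly negligible by tightness.

Composing the collision sequence with the clock $\mathsf N(Tt)/N$ proves the theorem. ∎

## A Proof of Proposition 2.2

We establish four statements. Each fails with probability at most $Ce^{-5\Lambda}$, after a union bound over the torus.

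*(a) Every horizontal or vertical segment of $Jk$ sites contains a mirror.* A given segment is empty with probability $(1-p)^{Jk}\le e^{-10\Lambda}$.

*(b) No wire meets $\Lambda$ or more distinct mirrors.* Join two non-isolated mirrors by a *short* edge if they share a line of a cell. Join them by a *long* edge if they share a lattice row or column and are within distance $Jk$. By (a), the mirrors on a wire lie in one component of this graph.

Every vertex has a short edge. A component with $n$ vertices therefore has a spanning tree with at least $n/2$ short edges. There are at most $8^n$ rooted plane trees with $n$ vertices and edges labelled short or long. So the expected number of such trees is at most

$$e^{5\Lambda}\,8^n(2kp)^{n/2}(4Jkp)^{n/2}\le e^{5\Lambda}(C\Lambda\delta)^{n/2}.$$

Summing over $n\ge\Lambda$ proves (b). Statements (a) and (b) give part 1 of the proposition.

Now fix a cell $B$ and a direction $v'$, say horizontal. Consider the strip formed by the cells $B,B+v',\dots,B+Jv'$. Call one of its $k$ rows *spoiled* if it has a mirror in $B$ and a non-isolated mirror somewhere in the strip.

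*(c) At most $C\Lambda\delta m$ rows are spoiled.* A cell contains $2m$ mirrors on average. By Chernoff's bound, we may assume that every cell contains at most $3m$. Expose the rows from bottom to top, stopping if this bound is violated.

Consider the event that the next row has a mirror in $B$, and also has either two mirrors in one cell or a mirror in an already occupied column. Its conditional probability is at most

$$(1+J\delta)(\delta^2+3mp)\le C\Lambda\delta^2.$$

The number of such rows is dominated by a binomial variable of mean $C\Lambda\delta^2k\le C\Lambda\delta m$. Repeat the exposure from top to bottom. Every spoiled row is counted in one of the two exposures, so Chernoff's bound proves (c).

In an unspoiled row with a mirror in $B$, that mirror and the next one in direction $v'$ are both isolated, by (a). The wire between them is straight. This gives part 2.

Finally, fix two orientations and $1\le j\le J$. Let $n_j$ count the rows that have exactly one mirror in $B$ and exactly one in $B+jv'$, with the prescribed orientations, and none in between.

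*(d) We have $\sum_{j\le J}|n_j-m\pi(j)/2|\le C\Lambda\delta m$.* The variable $n_j$ is binomial, with mean

$$k(\delta/2)^2(1-p)^{(j+1)k-2}=\tfrac12m\,\pi(j)\,(1+O(\Lambda\delta)).$$

Bernstein's inequality gives $|n_j-\mathbb En_j|\le C(\sqrt{\Lambda m\pi(j)}+\Lambda)$ with the required probability. The sum of these errors is at most $C\sqrt{\Lambda m/\delta}+CJ\Lambda$. This is $O(\Lambda\delta m)$, because $m\asymp\delta^{-3}$.

The counts $n_j$ and the corresponding wire counts $K_{uw}$ differ only through spoiled rows. For a fixed node $u$, each row contributes at most once to either family. Thus (c) and (d) give part 3. ∎
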